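\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{teor}[lemm]{Theorem}
\theoremstyle{definition}
\newtheorem{deff}[lemm]{Definition}
\newtheorem{oss}[lemm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fh}{\mathfrak h}
\newcommand{\bxi}{{\boldsymbol\xi}}
\newcommand{\bet}{{\boldsymbol\eta}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}

\title{\bf Orthogonal Dualities and\\ Quadratic Exponential Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We classify the orthogonal dualities of product form for Markov processes with a homogeneous stationary product measure and finitely many conservation laws. Nothing is assumed on the form of the generator, and the duality functions are not assumed to be polynomials. The single-site laws of the conserved quantities that allow a Markov dual are exactly the affine images of products of simple quadratic laws. The duality functions, conditioned on the conserved quantities, are then explicit polynomials of Meixner type. If the dual conserves the number of particles but may have rates of both signs, exactly one further class of factors appears. It is built from Wishart laws and representations of Jordan algebras. The proof also solves Letac's problem of classifying the natural exponential families on $\R^d$ with quadratic variance function: up to affine maps, they are the products of simple quadratic families and Wishart families.
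\end{abstract}

\section{Motivations and main results}

\subsection{Introduction}

Franceschini and Giardin\`a \cite{FG} proved that six conservative Markov processes have duality functions which are products of polynomials orthogonal for the stationary measure. The processes are the exclusion process (SEP), the inclusion process (SIP), independent walkers (IRW), the Brownian momentum and energy processes (BMP, BEP) and the Kipnis--Marchioro--Presutti process (KMP). The polynomials are those of Krawtchouk, Meixner, Charlier, Hermite and Laguerre. Here we determine all the measures and functions that can occur in such a statement, for any number of conservation laws.

Many sufficient conditions are known. Groenevelt \cite{Gro} derived orthogonal dualities from representations of Lie algebras, and Zhou \cite{Zhou} treated systems with several species. Floreani, Jansen, Redig and Wagner \cite{FJRW} obtained orthogonal intertwiners for reversible consistent particle systems. The converse results that we know of concern one conservation law. Redig and Sau \cite{RS} showed that, among particle systems with jump rates of the form $u(x_i)v(x_j)$, only SEP, SIP and IRW have a nontrivial factorized self-duality, and they found the self-duality functions. Franceschini, Gon\c{c}alves, Hayashi and Sasada \cite{FGHS} studied conservative processes that preserve the degree of polynomials. They showed that the stationary marginal is one of the six laws with quadratic variance function of Meixner \cite{Mei} and Morris \cite{Mor}, and that each of these occurs for a redistribution model.

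With $d\ge2$ conservation laws one runs into the classification of quadratic variance functions on $\R^d$. This problem was posed by Letac \cite{Let} and is stated as open in \cite{HL}. Casalis solved two cases. Homogeneous quadratic variance functions give the Wishart laws \cite{Cas91}, and those with quadratic part $a\,mm^T$ give $2d+4$ types \cite{Cas96}. Recently Catrina, Derdzinski and Stan \cite{CDS} described the related class of $1$-Meixner random vectors, which for $d=1$ consists of the Gaussian and gamma laws. We solve Letac's problem in general, together with a weighted version that the duality problem requires.

\subsection{Results}

Let $(E,\mu)$ be a probability space and $N\ge2$. We consider a Markov process on $E^N$ with stationary measure $\mu^{\otimes N}$ and strongly continuous semigroup $e^{tL}$ on $L^2(\mu^{\otimes N})$. Reversibility is not assumed. A function is \emph{invariant} if it is fixed by the semigroup.

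\begin{deff}[Conservation laws]\label{cons}
Let $T:E\to\R^d$, $d\ge1$, have finite moments of all orders and nonsingular covariance. Put $S=\sum_{i=1}^NT(x_i)$. We call $T$ a \emph{complete set of conserved quantities} if:
\begin{itemize}
\item[(C1)] the invariant functions in $L^2$ are the square integrable functions of $S$;
\item[(C2)] whenever $h\in L^2(\mu)$ and $\sum_ih(x_i)$ is invariant, $h$ is an affine function of $T$.
\end{itemize}
The law of $T$ is denoted by $\nu$.
\end{deff}

\begin{deff}[Orthogonal duality]\label{dual}
Let $(h_\xi)_{\xi\in\Xi}$ be a countable family of nonzero, pairwise orthogonal functions in $L^2(\mu)$, with $h_0=1$, whose closed span $H$ contains the polynomials in $T$. For $\bxi\in\Xi^N$ put $D_\bxi(\mathbf x)=\prod_ih_{\xi_i}(x_i)$, and suppose that
\begin{equation}\label{du}
e^{tL}D_\bxi=\sum_{\bet\in\Xi^N}p_t(\bxi,\bet)\,D_\bet\qquad\text{in }L^2(\mu^{\otimes N}),\quad t\ge0 .
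\end{equation}
This is a \emph{stochastic orthogonal duality} if $p_t$ is the transition function of a Markov chain. It is a \emph{signed orthogonal duality} if there are integer particle numbers $|\xi|\ge1$ for $\xi\neq0$, with $|0|=0$, such that the real numbers $p_t(\bxi,\bet)$ vanish unless $\sum_i|\xi_i|=\sum_i|\eta_i|$.
\end{deff}

The dualities of \cite{FG} are stochastic orthogonal dualities with $T(x)=x$, or $T(x)=x^2$ for BMP.

A law on $\R^d$ is \emph{standard} if it is centered with identity covariance. For such a law let $\kappa(\theta)=\log\int e^{\la\theta,u\ra}\nu(du)$, and let $\theta(m)$ be the inverse of $m=\nabla\kappa(\theta)$. The \emph{variance function} is $V(m)=\kappa''(\theta(m))$. Polynomials $P_n$ are defined by
\begin{equation}\label{gen}
f_m(u):=e^{\la\theta(m),u\ra-\kappa(\theta(m))}=\sum_{n\in\N^d}P_n(u)\,\frac{m^n}{n!}\;.
\end{equation}
If $\nu$ has all moments but no exponential moments, these are read as formal power series.

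\begin{deff}[Casalis laws]
A law with exponential moments and nonsingular covariance is a \emph{Casalis law}, or simple quadratic, if $V(m)-a\,mm^T$ is affine in $m$ for some $a\in\R$.
\end{deff}

Up to affine maps these laws are the following \cite{Cas96}.
\begin{center}
\begin{tabular}{c|c|c|c}
\emph{Law} & \emph{Support} & $a$ & $P_n$ \emph{for} $d=1$\\ \hline
Poisson--Gaussian & $\N^j\times\R^{d-j}$ & $0$ & Charlier, Hermite\\
multinomial & $\{u\in\N^d:|u|\le M\}$ & $-1/M$ & Krawtchouk\\
negative multinomial & $\N^d$ & $>0$ & Meixner\\
negative multinomial--gamma & $\N^j\times\R_+\times\R^{d-j-1}$ & $>0$ & Laguerre\\
hyperbolic & $\N^{d-1}\times\R$ & $>0$ & Meixner--Pollaczek
\end{tabular}
\end{center}
For a product of standard Casalis laws with constants $a_1,a_2,\dots$, split $n=(n^{(1)},n^{(2)},\dots)$ accordingly and put
\begin{equation}\label{norm}
[n]=\prod_b\ \prod_{l=0}^{|n^{(b)}|-1}(1+la_b),\qquad\qquad \Phi_n=\frac{P_n}{[n]}\quad\text{if }[n]\ne0 .
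\end{equation}

\begin{deff}[Gauss--Wishart laws]\label{gw}
Let $J$ be a simple Euclidean Jordan algebra with unit $e$ and rank $r$. Let $\phi$ be a unital Jordan homomorphism from $J$ to the real symmetric $k\times k$ matrices, $k\ge0$. Define $q:\R^k\to J$ by $\tr(\theta\,q(z))=\frac12\la\phi(\theta)z,z\ra$. Let $Z$ be standard Gaussian in $\R^k$, and let $W\in J$ be independent of $Z$ with
\[
\E\, e^{\tr(\theta W)}=\det(e-\theta)^{-\lambda}\quad\text{for small }\theta,\qquad p:=\lambda+\frac k{2r}>0 .
\]
We call the law of $(W+q(Z),Z)$ a \emph{Gauss--Wishart law}. For $k=0$ it is a \emph{Wishart law}.
\end{deff}

By Gindikin's theorem \cite[Ch.~VII]{FK}, $W$ exists exactly when $\lambda\in\{0,\frac\delta2,\dots,(r-1)\frac\delta2\}$ or $\lambda>(r-1)\frac\delta2$, where $\delta$ is the Peirce constant of $J$.

Finally, take $E=\R^d$ and $\mu=\nu$. For $I\subset\{1,\dots,N\}$ let $\Pi_I$ be the conditional expectation given $S_I=\sum_{i\in I}x_i$ and $(x_i)_{i\notin I}$. A \emph{redistribution process} has generator
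\[
L=\sum_I\tau_I\,(\Pi_I-\Id),\qquad\tau_I\ge0 .
\]
KMP is the case where $\nu$ is a gamma law and $I$ runs over the edges of a graph.

\begin{teor}\label{teo}
\leavevmode
\begin{enumerate}
\item[i)] {\bf Stochastic duality.} Suppose that a process with a complete set of conserved quantities $T$ has a stochastic orthogonal duality. Then, after an affine change of $T$, the law $\nu$ is a product of standard Casalis laws. Moreover there is $c\in(\R\setminus\{0\})^d$ such that each $\E[h_\xi\mid T]$ is either zero or one of the polynomials $c^n\Phi_n(T)$.

Conversely, for such $\nu$ every redistribution process has a stochastic orthogonal duality with functions $\prod_i\Phi_{n_i}(x_i)$. At rate $\tau_I$ the dual resamples $(n_i)_{i\in I}$, keeping $\sum_{i\in I}n_i\in\N^d$ fixed, with probabilities proportional to $\prod_{i\in I}[n_i]/n_i!$.

\item[ii)] {\bf Signed duality.} Suppose that a process with a complete set of conserved quantities $T$ has a signed orthogonal duality. Then $\nu$ is an affine image of a product of Casalis laws and Gauss--Wishart laws. Conversely, for such $\nu$ every redistribution process has a signed orthogonal duality.

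\item[iii)] {\bf Sharpness.} Let $\nu$ be as in ii) and $N\ge3$. Then $T(x)=x$ is a complete set of conserved quantities for every redistribution process with $\tau_{\{1,\dots,N\}}>0$. Hence no law can be removed from either list.
\end{enumerate}
\end{teor}

\begin{teor}\label{letac}
A natural exponential family on $\R^d$ has a variance function which is a polynomial of degree at most two if and only if it is an affine image of a product of simple quadratic families and Wishart families.
\end{teor}

\subsection{Comments}

\paragraph{The polynomials and their normalization.}
If $T$ generates the $\sigma$-field of $E$, part i) says that the $h_\xi$ are exactly the $c^n\Phi_n(T)$. Thus the absence of the Hahn and Jacobi polynomials from \cite{FG} is forced: no family of polynomials in a single conserved quantity can occur outside the table. The normalization, found in \cite{FG} through a Gram--Schmidt ansatz, is also forced, up to the factor $c^n$. The six dualities of \cite{FG} are recovered in Remark \ref{six}.

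\paragraph{The two lists differ.}
The law of $(Z^2/2,Z)$, for a real Gaussian $Z$, is Gauss--Wishart with $r=k=1$ and $\lambda=0$. Its variance function has degree four, because $\mathrm{Var}(Z^2)=2(\E Z^2)^2-2(\E Z)^4$ for every Gaussian $Z$. So a Gaussian system whose conserved quantities are exactly momentum and energy may have a signed orthogonal duality, but never a stochastic one.

\paragraph{Scope.}
A hypothesis like Definition \ref{cons} is needed. The process that only exchanges the states of sites satisfies \eqref{du} for every $\mu$ and every orthogonal basis containing $1$, and it conserves every sum $\sum_ih(x_i)$. Theorem \ref{teo} classifies measures and duality functions; it does not list all the generators that share them. Duality functions that are not products over sites, such as those of asymmetric systems \cite{CFG}, are not covered.

\paragraph{Strategy and earlier ideas.}
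A duality forces orthogonality relations among the $P_n$. These give a finite-dimensional Lie algebra of first order differential operators, whose structure determines $\nu$. The polynomials \eqref{gen} were studied by Feinsilver \cite{Fei} and Pommeret \cite{Pom}. Pommeret linked orthogonality in different degrees to quadratic variance functions, and full orthogonality to simple quadratic ones. We reprove the parts of this that we use. Obtaining Jordan structures from graded Lie algebras is the classical method of Tits, Kantor and Koecher, see \cite{Sat}. The main external tool is the theorem of Cartan and Kobayashi--Nagano on prolongations.

\subsection{Paper organization}
Section \ref{prel} collects preliminaries. Section \ref{graded} classifies graded laws and proves Theorem \ref{letac}. Part i) of Theorem \ref{teo} is proved in Section \ref{stoch}, and parts ii) and iii) in Section \ref{signed}.

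\section{Preliminaries: exponential families and their polynomials}\label{prel}

Let $\nu$ be a standard law on $U=\R^d$ with finite moments. Scalar products in $L^2$ are written $(\cdot,\cdot)$. Since $\theta(m)=m+O(m^2)$, the polynomial $P_n$ is $u^n$ plus terms of lower degree, and the first ones are $1,u_1,\dots,u_d$. For $h\in L^2$ define the formal series
\[
\hat h(m)=(h,f_m)=\sum_n(h,P_n)\frac{m^n}{n!}\;.
\]
For $x\in U$ put $\ell_x(m)=\la x,m\ra$. Let $\partial_x=\la V(m)x,\nabla_m\ra$, which is the derivative with respect to $\theta$ in the direction $x$. We have $\hat1=1$. Differentiating \eqref{gen} shows that $h\mapsto\hat h$ turns multiplication of polynomials by $\la x,u\ra$ into the operator
\begin{equation}\label{X}
X_x=\partial_x+\ell_x .
\end{equation}

\medskip\noindent{\bf Gauss--Wishart laws.}
We use standard facts on Euclidean Jordan algebras \cite[Ch.~II--IV]{FK}. Such an algebra is an orthogonal sum of simple ideals. On a simple one, every associative scalar product is a multiple of $\tr(xy)$, and the matrix $\phi(x)$ has determinant $\det(x)^{k/r}$. The quadratic representation is $Q(s)x=2s(sx)-s^2x$. The differentials of $s^{-1}$ and $\log\det s$ are $-Q(s^{-1})$ and $\tr(s^{-1}\,\cdot)$.

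\begin{lemm}\label{lgw}
Let $J,\phi$ be as in Definition \ref{gw}, let $p>0$, and give $J$ the scalar product $p\tr(xy)$. A random vector $(\mathcal X,Z)\in J\oplus\R^k$ has the Gauss--Wishart law with $\lambda=p-k/(2r)$ if and only if $(\mathcal X/p-e,Z)$ has, near the origin, the cumulant function
\begin{equation}\label{kgw}
\kappa(\theta,\zeta)=-p\log\det(e-\theta)-p\tr\theta+\tfrac12\la\phi(e-\theta)^{-1}\zeta,\zeta\ra .
\end{equation}
\end{lemm}

\begin{proof}
In both cases $Z$ is standard Gaussian, so
\[
\E\, e^{\tr(\theta q(Z))+\la\zeta,Z\ra}=\det(e-\theta)^{-k/(2r)}\,e^{\frac12\la\phi(e-\theta)^{-1}\zeta,\zeta\ra}.
\]
By uniqueness of the Laplace transform in $\zeta$, formula \eqref{kgw} is equivalent to
$\E[e^{\tr(\theta\mathcal X)}\mid Z]=\det(e-\theta)^{-\lambda}e^{\tr(\theta q(Z))}$. This says that $W=\mathcal X-q(Z)$ is as in Definition \ref{gw}.
\end{proof}

The law \eqref{kgw} is standard. Put $s=(e-\theta)^{-1}-e$ and $\rho=\phi(e-\theta)^{-1}\zeta$. Then $m=(s+q(\rho)/p,\ \rho)$, and for $x\in J$, $y\in\R^k$,
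\begin{equation}\label{odegw}
\partial_xs=Q(e+s)x,\qquad\partial_x\rho=\phi(e+s)\phi(x)\rho,\qquad\partial_ys=0,\qquad\partial_y\rho=\phi(e+s)y .
\end{equation}

\medskip\noindent{\bf Graded laws.}
We call $\nu$ \emph{graded}, with weights $w_1,\dots,w_d>0$, if in some orthonormal coordinates
\[
(P_n,P_{n'})=0\qquad\text{whenever }w\cdot n\ne w\cdot n' .
\]
Products of graded laws are graded, since the $P_n$ factorize.

\begin{lemm}\label{ex}
Let $\nu$ be standard.
\begin{enumerate}
\item[a)] If $V$ is a polynomial of degree at most two, $\nu$ is graded with all weights $1$.
\item[b)] The law \eqref{kgw} is graded with weight $2$ on $J$ and weight $1$ on $\R^k$.
\item[c)] For a product of Casalis laws, $\hat P_n=[n]\,m^n$. That is, $(P_n,P_{n'})=\delta_{n,n'}\,n!\,[n]$.
\end{enumerate}
\end{lemm}

\begin{proof}
Give $u_j$ and $m_j$ the weight $w_j$. In a) and b), the series $\theta_j(m)$ has no term of weight less than $w_j$, and $\partial/\partial\theta_j$ is a polynomial vector field that raises weights by at most $w_j$. This is clear in a). In b) it follows from $\theta=e-(e+s)^{-1}$, $\zeta=\phi(e-\theta)\rho$ and \eqref{odegw}, since $s$ and $\rho$ are homogeneous polynomials in $m$ of weights $2$ and $1$. By the first property, all terms of $P_n$ have weight at most $w\cdot n$. By the second property and \eqref{X}, so do all terms of $\hat P_n=P_n(X)1$. Hence $(P_n,P_{n'})=0$ if $w\cdot n'>w\cdot n$.

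For c) consider one factor. By a), $\hat P_n$ is homogeneous of degree $|n|$, so it is the part of that degree in $X^n1$. The part of $X_x$ that raises the degree is $\ell_x(1+a\la m,\nabla_m\ra)$. This gives $[n]m^n$.
\end{proof}

Suppose that $\nu$ has exponential moments. Then polynomials are dense in $L^2(\nu)$, and likewise for the convolution powers of $\nu$. Write
\begin{equation}\label{G}
\prod_{i\in I}f_m(x_i)=\sum_nG^I_n\,m^n,\qquad G^I_n=\sum_{\sum_{i\in I}n_i=n}\ \prod_{i\in I}\frac{P_{n_i}(x_i)}{n_i!}\;.
\end{equation}
By \eqref{gen}, $G_n^I$ is a polynomial in $S_I$ with leading term $S_I^n/n!$. So the $G^I_n$ span a dense subspace of the square integrable functions of $S_I$.

\medskip\noindent{\bf Prolongations.}
For a complex Lie algebra $\fh\subset\mathfrak{gl}(\C^d)$, let $\fh^{(1)}$ be the space of symmetric bilinear maps $b:\C^d\times\C^d\to\C^d$ such that $b(x,\cdot)\in\fh$ for all $x$.

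\begin{teor}[Cartan, Kobayashi--Nagano \cite{KN}; see {\cite[Theorem 1.1 and \S3.1]{FH}}]\label{ckn}
If $\fh$ acts irreducibly, then either $\fh$ is one of $\mathfrak{gl}_d$, $\mathfrak{sl}_d$, $\mathfrak{sp}_d$, $\C\Id\oplus\mathfrak{sp}_d$, or $\dim\fh^{(1)}\in\{0,d\}$.
\end{teor}

The four listed algebras act irreducibly on $\mathrm{Sym}^2\C^d$.

\section{Graded laws: proof of Theorem \ref{letac}}\label{graded}

\begin{teor}\label{class}
Every graded law is an affine image of a product of Casalis laws and Gauss--Wishart laws. If all the weights are equal, Casalis laws and Wishart laws suffice.
\end{teor}

This implies Theorem \ref{letac}. Indeed, by Lemma \ref{ex} a) it applies to a standardized member of any quadratic family. The converse is immediate, since the Wishart law has $V(m)=Q(e+m)$ by \eqref{odegw}. In the rest of this section $\nu$ is a graded law.

\subsection{Ladder operators}

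Let $\mathcal F=\{\hat h: h\text{ a polynomial}\}$. We have $\hat h=0$ only if the polynomial $h$ vanishes $\nu$-a.e., so $\mathcal F$ inherits the scalar product of $L^2(\nu)$. Each $\hat P_n$ is a homogeneous polynomial of weight $w\cdot n$. Thus $\mathcal F$ consists of polynomials. It contains $1,m_1,\dots,m_d$, and
\begin{equation}\label{jet}
(F,1)=F(0),\qquad(F,m_j)=\frac{\partial F}{\partial m_j}(0),\qquad F\in\mathcal F .
\end{equation}

Let $\fg$ be the set of differential operators $X$ in $m$ of order at most one, with formal coefficients, that preserve $\mathcal F$ and have on $\mathcal F$ an adjoint $X^*$ of the same kind. Such an operator is determined by $X1,Xm_1,\dots,Xm_d$, and therefore has polynomial coefficients. The set $\fg$ is a Lie algebra stable under $*$. It contains the constants and the commuting symmetric operators $X_x$. For $X\in\fg$, the number $(F,X1)=(X^*F)(0)$ is a linear combination of the functionals \eqref{jet}. Hence $X1$ is affine.

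Let $\fk=\{X\in\fg:X1=X^*1=0\}$. For $X\in\fk$, the vector field $X^*$ vanishes at the origin, because $(X^*m_j)(0)=(m_j,X1)=0$. So $(F,Xm_j)=(X^*F,m_j)$ is a combination of first derivatives of $F$ at $0$, and $Xm_j$ is linear. We identify $X$ with the matrix $M$ such that $X\ell_x=\ell_{Mx}$. Then $\fk$ is a Lie subalgebra of $\mathfrak{gl}(U)$, and $*$ is transposition.

The operator $\sum_jw_jm_j\,\partial/\partial m_j$ multiplies $\hat P_n$ by $w\cdot n$, so it is symmetric. Hence $\mathcal E=\mathrm{diag}(w)$ lies in $\fk$. We replace it by a central element as follows. The algebra $\fk_\C$ is spanned by its skew-Hermitian elements. The closed group generated by their exponentials is compact and normalizes $\fk_\C$. Average the conjugates of $\mathcal E$ over this group and take the real part. The result, still called $\mathcal E$, is a positive definite symmetric matrix in the center of $\fk$. If all the weights are equal, $\mathcal E$ is scalar.

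From now on the weight of a polynomial or of an operator is its eigenvalue for $\mathcal E$ or $\mathrm{ad}\,\mathcal E$. Nonconstant homogeneous polynomials have positive weight. Every $X\in\fg$ is a finite sum of homogeneous components, and these lie in $\fg$. So $\fg=\fg_-\oplus\fg_0\oplus\fg_+$ according to the sign of the weight, and $*$ reverses weights.

Elements of $\fg_-$ annihilate $1$. If $X\in\fg_0$, then $X1$ and $X^*1$ are the same constant. As $\mathcal E$ is central in $\fk$, this gives $\fg_0=\R\oplus\fk$. If $X\in\fg_+$, then $X1$ is a linear form. It determines $X$, because $X1=0$ implies $X\in\fk\cap\fg_+=0$. Since $X_x$ is symmetric and $X_x1=\ell_x$, we conclude that
\[
X_x=A_x^++B_x+A_x^-,\qquad A_x^\pm\in\fg_\pm,\quad A_x^-=(A_x^+)^*,\quad A_x^+1=\ell_x,\quad B_x=B_x^T\in\fk ,
\]
and that $x\mapsto A_x^\pm$ are isomorphisms from $U$ onto $\fg_\pm$. In particular $\dim\fg<\infty$. Evaluating on $1$, and then taking adjoints, we find
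\[
[M,A_x^+]=A^+_{Mx},\qquad[M,A_x^-]=-A^-_{M^Tx},\qquad M\in\fk .
\]
If $x,y$ are eigenvectors of $\mathcal E$, the component of highest weight in $[X_x,X_y]=0$ is $[A_x^+,A_y^+]$. Hence $\fg_+$ and $\fg_-$ are abelian. The remaining bracket has the form
\begin{equation}\label{br}
[A_y^-,A_x^+]=\la x,y\ra+K(x,y)+A^+_{\Gamma_xy}+A^-_{\Gamma_yx},\qquad K(x,y)=K(y,x)^T\in\fk,
\end{equation}
because taking adjoints exchanges $x$ and $y$. This defines $K$ and the matrices $\Gamma_x$, which are linear in $x$. Each $\Gamma_x$ is symmetric, since $\la\Gamma_xy,z\ra=(\ell_x,A_y^+A_z^+1)$. If $\mathcal E$ is scalar, the bracket \eqref{br} has weight zero, and so $\Gamma=0$.

\begin{lemm}
For $x,y,z\in U$ and $M\in\fk$,
\begin{align}
[M,K(x,y)]&=K(Mx,y)-K(x,M^Ty),\label{i1}\\
\Gamma_{Mx}&=M\Gamma_x+\Gamma_xM^T,\label{i2}\\
K(x,y)z+\Gamma_z\Gamma_yx&=K(z,y)x+\Gamma_x\Gamma_yz,\label{i3}\\
B_xy-\Gamma_xy&=B_yx-\Gamma_yx,\label{i4}\\
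[B_x,B_y]&=K(x,y)-K(y,x).\label{i5}
\end{align}
\end{lemm}

\begin{proof}
Apply $\mathrm{ad}\,M$ to \eqref{br}. The components in $\fk$ and $\fg_+$ give \eqref{i1} and \eqref{i2}. Since $\fg_+$ is abelian, $[[A_y^-,A_x^+],A_z^+]$ is symmetric in $x,z$, and its component in $\fg_+$ gives \eqref{i3}. The components of $[X_x,X_y]=0$ in $\fg_+$ and $\fk$ give \eqref{i4} and \eqref{i5}.
\end{proof}

\begin{lemm}\label{rad}
There is a $\fk$-invariant subspace $R\subset U$ which contains the image of every $\Gamma_x$, and such that $\Gamma_y=0$ and $K(y,\cdot)=K(\cdot,y)=0$ for all $y\in R$.
\end{lemm}

\begin{proof}
Let $\beta$ be the Killing form of $\fg$ and $\mathfrak r$ its kernel. This is an ideal, hence graded, and it contains the constants. For $0\ne M\in\fk$,
\[
\beta(M,M^T)=2\tr(MM^T)+\tr_\fk(\mathrm{ad}\,M\ \mathrm{ad}\,M^T)>0,
\]
because $\mathrm{ad}\,M^T$ is the Hilbert--Schmidt adjoint of $\mathrm{ad}\,M$ on $\fk$. So $\mathfrak r\cap\fk=0$. Put $R=\{y:A_y^+\in\mathfrak r\}$. It is $\fk$-invariant, and \eqref{br} shows that $K(y,\cdot)=0$ for $y\in R$. Transposing gives $K(\cdot,y)=0$.

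The form $\beta$ only pairs opposite weights. Hence, for all $x,y,z$,
\[
\beta(A^+_{\Gamma_xy},A_z^-)=\beta([A_y^-,A_x^+],A_z^-)=-\beta(A_x^+,[A_y^-,A_z^-])=0,
\]
and so $\Gamma_xy\in R$. Finally, $R$ is spanned by eigenvectors of $\mathcal E$. For such a vector $y$, the bracket $[A_y^-,A_y^+]$ has weight zero, so $\Gamma_yy=0$. Then \eqref{i3} with $x=y$ reads $\Gamma_y^2=0$. Since $\Gamma_y$ is symmetric, it vanishes.
\end{proof}

\subsection{The equation for the mean}

Define $\gamma:U\to U$ by $\la\gamma(v),x\ra=\frac12\la\Gamma_xv,v\ra$. By Lemma \ref{rad}, $\gamma(v)$ lies in $R^\perp$ and depends only on the component of $v$ in $R$. So $m=v+\gamma(v)$ is a polynomial change of variables, with inverse $v=m-\gamma(m)$.

\begin{lemm}
As a function of $\theta$, the variable $v$ satisfies
\begin{equation}\label{ode}
\partial_xv=x+B_xv+\Gamma_vx+\tfrac12\big(K(v,x)v+\Gamma_v\Gamma_xv\big),\qquad v(0)=0 .
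\end{equation}
The series $\kappa$ converges near $0$, and it is determined by \eqref{ode} and $\nabla\kappa=v+\gamma(v)$.
\end{lemm}

\begin{proof}
By \eqref{X}, $\partial_x$ is the first order part of $X_x$. We compute it in the coordinates $v$, in which $\ell_x=\la x,v\ra+\frac12\la\Gamma_xv,v\ra$. The operator $A_y^-$ is a vector field. By \eqref{br}, and since $\Gamma_xy\in R$,
\[
A_y^-\ell_x=\la x,y\ra+\ell_{\Gamma_xy}=\la x,y\ra+\la\Gamma_xy,v\ra .
\]
So $A_y^-$ is the constant field $y$. By \eqref{i2}, an element $M\in\fk$ is the linear field $M^Tv$. Let $a_x(v)$ be the first order part of $A_x^+$. It vanishes at $0$, because $A_x^+\in\fg_+$. By \eqref{br}, its derivative in the direction $y$ is
\[
K(y,x)v+a_{\Gamma_xy}(v)+\Gamma_yx .
\]
For $x\in R$ this gives $a_x(v)=\Gamma_vx$. For general $x$ the middle term is therefore $\Gamma_v\Gamma_xy$, and integration gives $a_x(v)=\Gamma_vx+\frac12(K(v,x)v+\Gamma_v\Gamma_xv)$. This proves \eqref{ode}.

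Along the rays $t\mapsto t\theta$, equation \eqref{ode} is an ordinary differential equation which is polynomial in $(v,\theta)$. So its formal solution is unique and convergent.
\end{proof}

In particular $\nu$ has exponential moments and is determined by $\kappa$.

\begin{lemm}\label{split}
Let $U=U'\oplus U''$ be an orthogonal decomposition, invariant under all $B_x$, $K(x,y)$ and $\Gamma_x$. Suppose that $\Gamma_xy=0$ when $x,y$ lie in different summands. Then $B_xy$ and $K(x,y)z$ also vanish when two of the arguments lie in different summands. The system \eqref{ode} decouples, and $\nu$ is the product of its marginals on $U'$ and $U''$.
\end{lemm}

\begin{proof}
Let $x,z$ lie in different summands. By \eqref{i4} and \eqref{i3}, $B_xz=B_zx$ and $K(x,y)z=K(z,y)x$. These vectors lie in $U'\cap U''=0$. If $x,z,z'$ lie in one summand and $y$ in the other, then $\la K(x,y)z,z'\ra=\la z,K(y,x)z'\ra=0$. Thus \eqref{ode} and $\gamma$ split, and $\kappa$ is the sum of a function on $U'$ and a function on $U''$.
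\end{proof}

\subsection{The quadratic case}\label{quad}

Suppose that $\Gamma=0$, on $U$ or on a summand as in Lemma \ref{split}, which we rename $U$. We show that the corresponding law is a product of Casalis laws and affine images of Wishart laws. Now $v=m$, and
\begin{equation}\label{V}
V(m)x=x+B_xm+\tfrac12K(m,x)m,\qquad B_xy=B_yx,\qquad K(x,y)z=K(z,y)x .
\end{equation}
The form $\la K(x,y)z,z'\ra$ is symmetric in $x,z$ and, by transposition, in $y,z'$. It defines an operator $\mathcal A$ on $\mathrm{Sym}^2U$ through $\la\mathcal A(x\odot z),y\odot z'\ra=\la K(x,y)z,z'\ra$. Identity \eqref{i1} says that $\mathcal A$ commutes with the action of $M$ on $\mathrm{Sym}^2U$. If $\mathcal A$ is scalar, then $\frac12K(m,x)m=a\la m,x\ra m$ for some $a$, and $\nu$ is a Casalis law.

Let $\fh$ be the real span of all $B_x$ and $K(x,y)$. It is closed under transposition, and it is a Lie algebra by \eqref{i1} and \eqref{i5}. By Lemma \ref{split} we may assume that it acts irreducibly on $U$. Then every symmetric matrix commuting with $\fh$ is scalar. We may also assume that $\mathcal A$ is not scalar, so that $K\ne0$ and $d=\dim U\ge2$.

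\medskip\noindent\emph{Step 1: $\fh_\C$ acts irreducibly on $U_\C$.}
Otherwise the Hermitian projection onto a proper invariant subspace commutes with $\fh$. Its real part is scalar. Its imaginary part $\Omega$ is then a nonzero skew matrix commuting with $\fh$, and so is invertible.

Let $b$ be a totally symmetric form in three or more variables with $b(\dots,\Omega y,z)=-b(\dots,y,\Omega z)$. Moving $\Omega$ around a cycle of three slots changes the sign, so $b=0$. Applied to $\la B_xy,z\ra$, this gives $B=0$. Then $K(x,y)=K(y,x)$ by \eqref{i5}, so $\la K(x,y)z,z'\ra$ is totally symmetric, and it vanishes too. This contradicts $K\ne0$.

\medskip\noindent\emph{Step 2: there is $e\in U$ such that $B_x=K(x,e)$ for all $x$.}
Since $\mathcal A$ is not scalar, Schur's lemma shows that $\fh_\C$ is reducible on $\mathrm{Sym}^2U_\C$. By Theorem \ref{ckn}, $\dim\fh_\C^{(1)}\le d$. For each $y\in U_\C$, the map $(x,z)\mapsto K(x,y)z$ belongs to $\fh_\C^{(1)}$ by \eqref{V}. The set of $y$ for which it vanishes is invariant by \eqref{i1}, hence is zero. So these maps exhaust $\fh_\C^{(1)}$. The map $(x,z)\mapsto B_xz$ also belongs to $\fh_\C^{(1)}$. This gives $e\in U_\C$, and we take its real part.

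\medskip\noindent\emph{Step 3: $B_e=2\,\Id$.}
Identity \eqref{i1} with $M=B_z$ and $y=e$ gives
\begin{equation}\label{star}
K(x,B_ez)=B_{B_xz}+[B_x,B_z].
\end{equation}
By \eqref{i5}, $[B_x,B_e]=B_x-B_x^T=0$. By \eqref{star} and transposition, $B_e$ therefore commutes with $K(x,y)$ whenever $x$ or $y$ is in the image of $B_e$. By \eqref{i1} it also does so when $x$ and $y$ are both in its kernel. Hence $B_e=c\,\Id$ for some $c\in\R$.

Antisymmetrizing \eqref{star} and using \eqref{i5}, we get $(c-2)[B_x,B_z]=0$. If all the $B_x$ commuted, then by \eqref{i5} the Lie algebra $\fh$ would consist of symmetric matrices. It would be abelian, and irreducibility would force $d=1$. So $c=2$.

\medskip\noindent\emph{Step 4: the Jordan algebra.}
The product $xy=\frac12B_xy$ is commutative with unit $e$, and $\la xy,z\ra=\la y,xz\ra$. By \eqref{star},
\[
K(x,z)=B_{xz}+\tfrac12[B_x,B_z].
\]
In particular $K(x,x)=B_{x^2}$. Then \eqref{i1} and \eqref{i5} give
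\[
[B_x,B_{x^2}]=2K(x^2,x)-2K(x,x^2)=-2[B_x,B_{x^2}] .
\]
So $[B_x,B_{x^2}]=0$, which is the Jordan identity. Thus $U$ is a Euclidean Jordan algebra. It is simple, because its ideals are $\fh$-invariant. The formula for $K$ gives $\frac12K(m,x)m=Q(m)x$, so \eqref{V} becomes $V(m)=Q(e+m)$. This is \eqref{odegw} with $k=0$. By Lemma \ref{lgw}, $\nu$ is an affine image of a Wishart law.

\medskip
This proves Theorem \ref{class} for equal weights, and with it Theorem \ref{letac}.

\subsection{The general case}

Let $J$ be the orthogonal complement of $\{x:\Gamma_x=0\}$, and let $Y$ be the sum of the images of the $\Gamma_x$. By Lemma \ref{rad}, $J\subset R^\perp$ and $Y\subset R$. Both are $\fk$-invariant by \eqref{i2}. Lemma \ref{split} applies to $J\oplus Y$ and its orthogonal complement. On the complement $\Gamma=0$, and Section \ref{quad} applies. It remains to identify the marginal on $J\oplus Y$.

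Let $x,x'\in J$ and $y\in Y$. Identity \eqref{i4} reads $B_xy-\Gamma_xy=B_yx$. The left side is in $Y$ and the right side is in $J$, so both vanish. Together with \eqref{i3} and Lemma \ref{rad}, this gives
\begin{equation}\label{onY}
B_xy=\Gamma_xy,\qquad B_yx=0,\qquad K(x,x')y=\Gamma_x\Gamma_{x'}y .
\end{equation}
By \eqref{i2}, $B_y\Gamma_x+\Gamma_xB_y=\Gamma_{B_yx}=0$. By \eqref{i5}, $B_y$ commutes with $B_x$, which equals $\Gamma_x$ on $Y$. Hence $B_y\Gamma_x=0$, and so $B_y$ vanishes on all of $J\oplus Y$.

Put $\phi(x)=\Gamma_x|_Y$ and $xx'=\frac12B_xx'$. The map $\phi$ is injective on $J$. For $s\in J$, \eqref{i2} and \eqref{onY} give
\[
\phi(xx')=\tfrac12\big(\phi(x)\phi(x')+\phi(x')\phi(x)\big),\qquad\phi\big(K(s,x)s\big)=2\phi(s)\phi(x)\phi(s).
\]
So $J$ is isomorphic to a Jordan algebra of symmetric matrices, and $K(s,x)s=2Q(s)x$. If $(x_j)$ is a basis of $J$, the matrix $\sum_j\phi(x_j)^2$ is invertible on $Y$. The identity is a polynomial in it without constant term. Hence $J$ has a unit $e$ with $\phi(e)=\Id$. The scalar product is associative, since $B_x$ is symmetric.

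Write $v=s+\rho$ with $s\in J$ and $\rho\in Y$. Equation \eqref{ode} becomes
\[
\partial_xv=\big(x+2xs+Q(s)x\big)+\big(\phi(x)\rho+\phi(s)\phi(x)\rho\big),\qquad\partial_yv=y+\phi(s)y .
\]
This is the system \eqref{odegw}. Let $J_b$ be the simple ideals of $J$, with units $e_b$. The system and the map $\gamma$ split along the orthogonal subspaces $J_b\oplus\phi(e_b)Y$. On $J_b$ the scalar product is $p_b\tr(xx')$ with $p_b>0$, and there $\gamma=q/p_b$. So $\kappa$ is a sum of functions of the form \eqref{kgw}. Lemma \ref{lgw} completes the proof of Theorem \ref{class}. \qed

\section{Stochastic duality: proof of Theorem \ref{teo} part i)}\label{stoch}

\subsection{Necessity}

Take $T$ standard, and put $\hat h=(h,f_m(T))$ for $h\in L^2(\mu)$. Let $\Pi$ be the orthogonal projection onto the invariant functions, and let $\pi=\lim_{t\to\infty}p_t$ entrywise. By the mean ergodic theorem and \eqref{du}, $\Pi$ preserves $H^{\otimes N}$ and $\Pi D_\bxi=\sum_\bet\pi(\bxi,\bet)D_\bet$. Since $\Pi$ is symmetric,
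\[
\pi(\bxi,\bet)\|D_\bet\|^2=\pi(\bet,\bxi)\|D_\bxi\|^2 .
\]
If $\pi(\bxi,\bet)>0$, then $\bet$ is positive recurrent, and by this identity so is $\bxi$. Hence $\Pi D_\bxi=0$ unless $\bxi$ belongs to a positive recurrent class $C$. In that case
\[
\Pi D_\bxi=\Psi_C:=\sum_{\bet\in C}\pi_C(\bet)D_\bet,
\]
where $\pi_C>0$ is the stationary law on $C$. The $\Psi_C$ form an orthogonal basis of the invariant functions in $H^{\otimes N}$.

Call $C$ \emph{elementary} if each of its configurations has exactly one nonzero entry. Then $\Psi_C$ is a sum of centered functions of single sites. It is symmetric in the sites by (C1), so it is a linear function of $S$ by (C2). Conversely, the expansion of a linear function of $S$ in the $D_\bet$ only involves configurations with one nonzero entry. Distinct classes are disjoint, so such a function is a combination of elementary $\Psi_C$. Thus there are exactly $d$ elementary classes $C_1,\dots,C_d$. After a rotation of $T$, we have $\Psi_{C_j}=c_jS_j/N$ with $c_j\neq0$.

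The coefficients of $\mathbf f_m=\prod_if_m(T(x_i))$ are polynomials in $S$, hence invariant. Therefore
\begin{equation}\label{mult}
\prod_{i=1}^N\hat h_{\xi_i}(m)=(D_\bxi,\mathbf f_m)=(\Pi D_\bxi,\mathbf f_m).
\end{equation}
This series is constant on each positive recurrent class, and it is zero outside these classes.

We claim that every nonzero $\hat h_\xi$ equals $c^nm^n$ for some $n$. We argue by induction on the order of vanishing at $m=0$. We have $\hat h_0=1$, and $\hat h_\xi(0)=0$ for $\xi\ne0$. Let $\xi\neq0$ and $\hat h_\xi\ne0$. By \eqref{mult}, the configuration $(\xi,0,\dots,0)$ lies in a positive recurrent class $C$, and $C$ does not contain $(0,\dots,0)$. If $C=C_j$, then \eqref{mult} gives $\hat h_\xi=c_jm_j$. Otherwise $C$ contains a configuration $\bet$ with at least two nonzero entries, and $\hat h_\xi=\prod_i\hat h_{\eta_i}$. Each factor vanishes to lower order than $\hat h_\xi$, and the claim follows.

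By the claim, each $h_\xi$ is orthogonal to all the $P_n(T)$ but at most one. Since $P_n(T)\in H$, Parseval's identity shows that the $P_n$ are pairwise orthogonal. So $\nu$ is graded with equal weights, and $\Gamma=0$. Moreover $\mathcal F$ is spanned by pairwise orthogonal monomials, so $\fk$ contains all diagonal matrices.

A Lie algebra of matrices containing the diagonal ones is spanned by matrix units. Since $\fk$ is closed under transposition, $\fk=\bigoplus_b\mathfrak{gl}(U_b)$ for a decomposition of $U$ into coordinate subspaces $U_b$. By Lemma \ref{split}, $\nu$ is the product of its marginals on the $U_b$. On each $U_b$ the operator $\mathcal A$ of Section \ref{quad} commutes with $\mathfrak{gl}(U_b)$, so it is scalar. Hence each marginal is a Casalis law.

Finally, let $\hat h_\xi=c^nm^n$. Then $P_n\ne0$ in $L^2(\nu)$, so $[n]\ne0$ and $\hat\Phi_n=m^n$ by Lemma \ref{ex} c). The function $\E[h_\xi\mid T]-c^n\Phi_n(T)$ is thus orthogonal to all polynomials in $T$, and it vanishes. \qed

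\subsection{Duality for redistribution processes}

Let $\nu$ be a product of standard Casalis laws, and put $\omega(n)=[n]/n!$ and $\Xi=\{n:[n]\ne0\}$. By Lemma \ref{ex} c), $\omega\ge0$ and $(\Phi_n)_{n\in\Xi}$ is an orthogonal basis of $L^2(\nu)$, with $\|\Phi_n\|^2=1/\omega(n)$. Formula \eqref{G} becomes
\[
G_n^I=\sum_{\sum_{i\in I}n_i'=n}\ \prod_{i\in I}\omega(n_i')\,\Phi_{n_i'}(x_i),\qquad
\|G_n^I\|^2=\sum_{\sum_{i\in I}n_i'=n}\ \prod_{i\in I}\omega(n_i') ,
\]
with $n_i'\in\Xi$. The nonzero $G_n^I$ form an orthogonal basis of the square integrable functions of $S_I$. The scalar product of $\prod_{i\in I}\Phi_{n_i}(x_i)$ with $G_n^I$ is $1$ if $n=\sum_{i\in I}n_i$, and $0$ otherwise. For this value of $n$,
\[
\Pi_I\prod_{i\in I}\Phi_{n_i}(x_i)=\frac{G_n^I}{\|G_n^I\|^2}\;.
\]
The right side is the average of $\prod_{i\in I}\Phi_{n_i'}(x_i)$ under the resampling law of Theorem \ref{teo}. So the two generators are dual. The dual moves within finite sets of configurations, and \eqref{du} follows by exponentiation. \qed

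\begin{oss}[The six known dualities]\label{six}
For the gamma law this is the KMP duality of \cite{FG}. The other five follow from \eqref{norm} and the reversibility argument of \cite{FJRW}. A generator that is symmetric on polynomials and does not raise degrees preserves the span of the $\prod_i\Phi_{n_i}$ of each total degree. Its matrix can therefore be read from leading terms.

Consider the jump rates $x_1(\alpha+\sigma x_2)$, with $\sigma=-1,0,1$ for SEP, IRW and SIP. On one edge, the part of the generator that preserves degrees is
\[
\sigma x_1x_2(\partial_{x_1}-\partial_{x_2})^2-\alpha(x_1-x_2)(\partial_{x_1}-\partial_{x_2}),
\]
with ordinary partial derivatives. For $\sigma=1$ this is also the generator of BEP. Here $a=\sigma/\alpha$, so up to a factor $c^n$ the leading term of $\Phi_n$ is $x^n/\prod_{l<n}(\alpha+\sigma l)$. On products of these monomials the operator acts as the generator with rates $n_1(\alpha+\sigma n_2)$ and $n_2(\alpha+\sigma n_1)$. For SEP one uses that $x^{\alpha+1}$ agrees on $\{0,\dots,\alpha\}$ with a polynomial of lower degree. Up to a constant time change, the squares of BMP form BEP with $\alpha=1/2$.
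\end{oss}

\section{Signed duality: proof of Theorem \ref{teo} parts ii) and iii)}\label{signed}

\subsection{Necessity}

Take $T$ standard. Let $\Delta$ be the bounded symmetric operator on $H$ with $\Delta h_\xi=2^{-|\xi|}h_\xi$. The total particle number is conserved, so $\Delta^{\otimes N}$ commutes with $e^{tL}$ on $H^{\otimes N}$. Hence it maps invariant functions to invariant functions.

In particular $\sum_i(\Delta T_j)(x_i)$ is invariant and centered. By (C2), $\Delta$ preserves the span of $T_1,\dots,T_d$. After a rotation of $T$ we have $\Delta T_j=2^{-w_j}T_j$ with integers $w_j\ge1$.

Apply $\Delta$ to each coefficient of $f_m(T)$, and call the resulting formal series $F$. Its constant term is $1$, so we can write $\log F=\sum_{n\ne0}g_nm^n$. The coefficients of $\prod_iF(x_i)=\Delta^{\otimes N}\prod_if_m(T(x_i))$ are invariant, hence functions of $S$. Taking the formal logarithm, we see that each $\sum_ig_n(x_i)$ is a function of $S$.

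We show by induction on $|n|$ that $g_n$ is affine in $T$. The function $g_n$ differs from a coefficient of $F$ by a polynomial in the $g_{n'}$ with $|n'|<|n|$. By induction this is a polynomial in $T$. So $g_n\in L^2(\mu)$, and (C1) and (C2) apply.

Thus $F=\exp(\la\theta',T\ra-b)$ for formal series $\theta'(m)$ and $b(m)$ without constant term. By the symmetry of $\Delta$, we have $(F,1)=1$ and $(F,T_j)=2^{-w_j}m_j=:m'_j$. The first identity gives $b=\kappa(\theta')$, and the second gives $\nabla\kappa(\theta')=m'$. So $F=f_{m'}(T)$, that is,
\[
\Delta P_n(T)=2^{-w\cdot n}P_n(T).
\]
Eigenvectors of $\Delta$ with different eigenvalues are orthogonal. Hence $\nu$ is graded, and Theorem \ref{class} applies. \qed

\subsection{Duality for redistribution processes}\label{suff}

After an affine change, a law in the list of part ii) is graded by Lemma \ref{ex}, and it has exponential moments. Choose an orthogonal basis of each space $\mathrm{span}\{P_n:w\cdot n=l\}$, and give its elements the particle number $l$. Let $\mathcal H_l$ be the span of the products $\prod_iP_{n_i}(x_i)$ with $\sum_iw\cdot n_i=l$. These spaces are finite-dimensional and mutually orthogonal, and their sum is dense.

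By \eqref{G}, the range of $\Pi_I$ is the closed span of the functions $G_n^I\prod_{i\notin I}P_{n_i}(x_i)$. Each of them lies in a single $\mathcal H_l$. So $\Pi_I$ preserves every $\mathcal H_l$, and so does $e^{tL}$. This is a signed orthogonal duality. \qed

\subsection{Sharpness}

Since $-(F,LF)=\sum_I\tau_I\|F-\Pi_IF\|^2$ and $\tau_{\{1,\dots,N\}}>0$, condition (C1) holds.

For (C2), let $h\in L^2(\nu)$ and $\sum_ih(x_i)=g(S)$. By Section \ref{suff}, the projection of this function on each $\mathcal H_l$ is of the same form, with $h$ and $g$ polynomials. So we may assume that $h$ and $g$ are polynomials. The identity then holds on $\Sigma^N$, where $\Sigma$ is the support of $\nu$.

Exchanging the coordinates of one factor of $\nu$ between two sites does not change $S$. It follows that, on $\Sigma$, $h$ is a sum of polynomials in the separate factors. Freezing the other coordinates shows that each of them satisfies an identity of the same kind. So we may assume that $\nu$ has one factor, written as in the table or as in Definition \ref{gw}.

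For the multinomial law, moving one particle gives $h(u+\epsilon_j)-h(u)=h(\epsilon_j)-h(0)$ whenever $u,u+\epsilon_j\in\Sigma$, where $\epsilon_j$ is the $j$-th unit vector. So $h$ is affine on $\Sigma$. For the other Casalis laws $\Sigma$ is Zariski dense, so the identity holds everywhere. Differentiating in $x_1$ and $x_2$ gives $g''=0$, and $h$ is affine.

For a Gauss--Wishart law, the support of $W$ is a closed cone, since the law of $tW$ for $t>0$ is an exponential tilt of that of $W$. So $\Sigma$ contains $0$ and is stable under the maps $\delta_t(\mathcal X,Z)=(t^2\mathcal X,tZ)$, $t\in\R$. Subtracting a constant, assume that $h(0)=0$. Then $h=g$ on $\Sigma$ and, as $N\ge3$,
\[
g(u+u'+u'')=g(u)+g(u')+g(u''),\qquad u,u',u''\in\Sigma .
\]
The same holds for each part $g_l$ of $g$ that is homogeneous of degree $l$ under $\delta_t$. Since $u=\delta_{-1/3}u+\delta_{2/3}u+\delta_{2/3}u$, we get
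\[
g_l=\big((-\tfrac13)^l+2(\tfrac23)^l\big)\,g_l\qquad\text{on }\Sigma .
\]
So $g_l$ vanishes on $\Sigma$ for $l\ge3$. The part $g_1$ is linear. The part $g_2$ is a linear function of $\mathcal X$ plus a quadratic form in $Z$. This form must be additive, so it is zero. Thus $h$ is affine on $\Sigma$, and (C2) holds. \qed

\end{document}
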